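\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cyl}{\mathbf C}
\newcommand{\lam}{\mathcal L}
\newcommand{\sing}{\mathcal S}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{I\!I}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
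\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Index and energy of phase transitions]{Morse index and energy of phase transitions\\ in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Morse index of a solution of the Allen--Cahn equation bounds its energy, uniformly in the small parameter. This holds on closed manifolds of positive Ricci curvature and in strictly convex domains, in dimensions three to seven, and on generic closed three-manifolds of positive scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

The Allen--Cahn equation describes the equilibria of two phases separated by a thin interface. On a compact Riemannian manifold $(M^n,g)$, with outward unit normal $\eta$ along the (possibly empty) boundary, it reads
\begin{equation}\label{eq:AC}
\eps^2\Delta u=u^3-u\quad\text{in }M,\qquad \partial_\eta u=0\quad\text{on }\partial M .
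\end{equation}
Its solutions are the critical points of the energy
\[
E_\eps(u)=\int_M\frac\eps2|\nabla u|^2+\frac{(1-u^2)^2}{4\eps},
\]
which approximates a multiple of the area of the interface as $\eps\to0$. We write $\ind(u)$ for the Morse index of $u$.

The geometric theory of \eqref{eq:AC} rests on two hypotheses. If the \emph{energy} is bounded, then the interfaces converge to a stationary integral varifold, by J.~Hutchinson and Y.~Tonegawa \cite{HT}. If the \emph{index} is bounded too, $M$ is closed and $3\le n\le7$, then the limit is a smooth embedded minimal hypersurface, by Tonegawa--Wickramasekera \cite{TW} and M.~Guaraco \cite{Gua}. Both bounds are also assumed in the multiplicity one theorem of O.~Chodosh and C.~Mantoulidis \cite{CM}, and in more recent regularity results such as \cite{Flo,LLW2}.

This article addresses the following question: \emph{in positive curvature, does the index bound already imply the energy bound?} Three known facts support it. First, in a convex domain or under positive Ricci curvature, solutions of index zero are constant (Casten--Holland \cite{CH}, Matano \cite{Mat}, Jimbo \cite{Jim}). Second, in a closed three-manifold of positive scalar curvature, connected embedded minimal surfaces of bounded index have bounded area (Chodosh--Ketover--Maximo \cite{CKM}, cf.\ also \cite{Car}). Third, an entire solution of finite index in $\R^n$ has energy $O(R^{n-1})$ in balls of radius $R$; this is due to Wang--Wei \cite{WW1} in the plane and was recently obtained in higher dimensions \cite{LWWW,Growth}. The last fact has no local counterpart, since a stable solution in a fixed ball may have any number of layers (Example~\ref{ex:warped}). To our knowledge, no energy bound independent of $\eps$ was known in the settings below for solutions of positive index.

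\subsection{Energy bounds}

Our first result extends the Casten--Holland--Matano theorem to every value of the index.

\begin{theorem}\label{thm:Ric}
Let $(M^n,g)$ be a compact, connected Riemannian manifold with $3\le n\le 7$. Assume that
\begin{enumerate}[label={\normalfont(\roman*)}]
\item \emph{either} $\Ric>0$ and $\partial M$ is empty or convex;
\item \emph{or} $\Ric\ge0$ and $\partial M$ is non-empty and strictly convex.
\end{enumerate}
Then for every $I\in\N$ there is $E_0=E_0(M,g,I)$ such that $E_\eps(u)\le E_0$ for every $\eps>0$ and every solution $u$ of \eqref{eq:AC} with $\ind(u)\le I$.
\end{theorem}

Case (ii) includes the bounded smooth domains of $\R^n$ whose boundary has positive principal curvatures. In dimension three the curvature hypothesis can be weakened. A metric is \emph{bumpy} if no closed immersed minimal surface has a non-trivial Jacobi field; such metrics are generic \cite{Whi17}.

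\begin{theorem}\label{thm:Scal}
The conclusion of Theorem~\ref{thm:Ric} holds on every closed three-manifold with a bumpy metric of positive scalar curvature.
\end{theorem}

\begin{remark}
On a closed manifold, $\Ric\ge0$ is not enough in Theorem~\ref{thm:Ric}. Bumpiness cannot be dropped from Theorem~\ref{thm:Scal}, although it is not needed in \cite{CKM}. See Section~\ref{sec:Examples}.
\end{remark}

Combining the two theorems with \cite{HT,TW,Gua,CM} gives compactness under an index bound alone. Set $\sigma=2\sqrt2/3$.

\begin{corollary}
Let $(M,g)$ be a closed manifold as in Theorem~\ref{thm:Ric} or Theorem~\ref{thm:Scal}, and let $u_j$ be solutions of bounded index with $\eps_j\to0$. Then, along a subsequence, $\sigma^{-1}$ times their energy measures converge to the area measure, with integer multiplicities, of a smooth, closed, embedded (possibly empty) minimal hypersurface. If $n=3$, all multiplicities are one.
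\end{corollary}

\begin{remark}
The restriction $n\le7$ enters only through the stable De Giorgi and stable Bernstein theorems, which we state in Section~\ref{sec:Inputs} and use as black boxes. The former, and the case $n=7$ of the latter, are the subject of preprints from 2026. We argue by contradiction, so $E_0$ is not explicit.
\end{remark}

\subsection{Interfaces with unboundedly many sheets}

We study a sequence of solutions with bounded index and diverging energy at two scales.
\begin{description}
\item[Microscopic behavior] Away from finitely many points the solutions are locally stable, and we show that their zero sets split into graphs of a fixed size. In Euclidean space, second order estimates for such graphs are due to Wang--Wei \cite{WW1,WW2}; see \cite{CM,LLW2} for results under energy bounds. We need a statement that allows any number of sheets, a curved metric and a Neumann condition. A first order estimate suffices, and we prove it directly from the stress-energy tensor, without the Toda system.
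\item[Macroscopic behavior] The sheets can be numbered locally, and two numberings differ by a sign and a translation. By Dirichlet's approximation theorem, there is a small frequency at which the cosine of the sheet number is almost well defined globally. This function has negligible Dirichlet energy and divides the interface into many parts. Hence one unstable direction of the whole interface yields arbitrarily many. The idea is related to classical arguments of Tischler \cite{Tis} and Plante \cite{Pla} on measured foliations.
\end{description}
The diverging part of the interface is therefore stable in the limit, which the curvature assumptions rule out. For Theorem~\ref{thm:Scal} this last step follows the lamination scheme of \cite{Car,CKM}, completed by a barrier argument.

\subsection{Structure of the article}

Section~\ref{sec:Notation} collects the basic identities. Sections~\ref{sec:Micro} and~\ref{sec:Macro} contain the two steps above. Theorems~\ref{thm:Ric} and~\ref{thm:Scal} are proved in Sections~\ref{sec:Ric} and~\ref{sec:Scal}, and Section~\ref{sec:Examples} presents the examples.

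\section{Notation and definitions}\label{sec:Notation}

\subsection{Basic notation}

From now on $M$ is compact and connected, $3\le n\le7$, and $\partial M$ is empty or convex, meaning that $\II(X,X)=\langle\nabla_X\eta,X\rangle\ge0$. We discard the solutions $\pm1$, so that $|u|<1$ by the maximum principle. Multiplying \eqref{eq:AC} by $u$ gives $E_\eps(u)\le \operatorname{vol}(M)/\eps$, so we may assume $\eps\le1$. We set
\[
w=1-u^2,\qquad \rho=\eps|\nabla u|^2,\qquad \xi=\frac{w^2}{4\eps}-\frac\rho2,\qquad e=\rho+\xi,\qquad \nu=\frac{\nabla u}{|\nabla u|}.
\]
Thus $e$ is the energy density. Expressions containing $\nu$ are integrated over $\{\nabla u\ne0\}$. We write $\Gamma=\{u=0\}$ and $H(t)=\tanh(t/\sqrt2)$. The Harnack inequality and gradient estimate for $1\pm u$, and comparison in $\{|u|>1/2\}$, give the standard bounds
\begin{equation}\label{eq:decay}
\eps|\nabla u|\le Cw,\qquad w\le C\exp\bigl(-c\,\eps^{-1}\dist(\cdot,\{|u|\le1/2\})\bigr).
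\end{equation}

The index of $u$ is that of the quadratic form
\[
Q(\varphi)=\int_M\eps|\nabla\varphi|^2+\eps^{-1}(3u^2-1)\varphi^2
\]
on $H^1(M)$. We call $u$ \emph{stable} in a relatively open set $U$ if $Q\ge0$ on functions compactly supported in $U$. These need not vanish on $\partial M$.

\subsection{Stress tensor and stability inequalities}

The tensor
\[
T=e\,g-\eps\,du\otimes du=\rho\,(g-\nu\otimes\nu)+\xi g
\]
is divergence free and satisfies $T\nabla u=\xi\nabla u$. On the boundary $T\eta=e\eta$. Hence, for $\chi\in C^1(\R)$ and every Lipschitz vector field $X$,
\begin{equation}\label{eq:stress}
\int_M\chi(u)\langle T,\nabla X\rangle=-\int_M\chi'(u)\,\xi\,\langle\nabla u,X\rangle+\int_{\partial M}\chi(u)\,e\,\langle X,\eta\rangle .
\end{equation}
The equation also gives $\nabla\xi=\rho\,((\dv\nu)\nu-\nabla_\nu\nu)$, so that
\begin{equation}\label{eq:gradxi}
|\nabla\xi|\le C\rho|\nabla\nu| .
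\end{equation}
We need the following version of Modica's inequality \cite{Mod}.

\begin{lemma}\label{lem:Modica}
If $\Ric\ge-K$ with $K\ge0$, then $\xi\ge-\frac14K\eps\,w^2\,(\frac32-\log w)$.
\end{lemma}

\begin{proof}
Rescale so that $\eps=1$ and $\Ric\ge-k$, where $k$ is the original value of $K\eps^2$. Write $u=H(v)$ and $G=|\nabla v|^2$. Then $\xi=\frac14w^2(1-G)$ and $\Delta v=\sqrt2\,u(G-1)$. For $P=\Delta-2\sqrt2\,u\nabla v\cdot\nabla$, Bochner's formula and a direct computation give
\[
PG\ge2wG(G-1)-2kG,\qquad P\log w=G(2u^2-w)+2u^2 .
\]
Therefore $P(G+k\log w)\ge wG\,(2(G-1)-3k)$. On the boundary, $\partial_\eta(G+k\log w)=-2\II(\nabla v,\nabla v)\le0$. By the maximum principle and Hopf's lemma, $G\le1+3k/2$ at a maximum point of $G+k\log w$. Since $\log w\le0$, we get $G+k\log w\le1+3k/2$ everywhere.
\end{proof}

Call a function $\varphi$ \emph{admissible} if it is bounded and locally Lipschitz on $\{\nabla u\neq0\}$, and $|\nabla u||\nabla\varphi|$ is bounded. For such functions we have the Sternberg--Zumbrun identity \cite{SZ}
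\begin{equation}\label{eq:SZ}
Q(|\nabla u|\varphi)=J(\varphi):=\int_M\rho\Bigl(|\nabla\varphi|^2-\bigl(|\nabla\nu|^2+\Ric(\nu,\nu)\bigr)\varphi^2\Bigr)-\int_{\partial M}\rho\,\II(\nu,\nu)\varphi^2 .
\end{equation}
When $\varphi$ vanishes near the critical set this is Bochner's formula, integrated by parts. In general one multiplies $\varphi$ by a cutoff function of $|\nabla u|/\delta$; the error is controlled by $\int_{\{\delta<|\nabla u|<2\delta\}}|\nabla^2u|^2$, which tends to zero with $\delta$.

Next, $\eps^2\Delta w-(3u^2-1)w=4\eps\xi$ and $\partial_\eta w=0$, whence
\begin{equation}\label{eq:wtest}
Q(w\varphi)=\eps\int_M w^2|\nabla\varphi|^2-4\int_M\xi w\varphi^2 .
\end{equation}
Lemma~\ref{lem:Modica} gives $\xi w\ge-C\eps w^2$. So, if $u$ is stable in $U$ and $\varphi$ is Lipschitz with compact support in $U$,
\begin{equation}\label{eq:stab}
\int\rho|\nabla\nu|^2\varphi^2\le C\int\rho\,(|\nabla\varphi|^2+\varphi^2),\qquad
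\int|\xi|w\varphi^2\le C\eps\int w^2(|\nabla\varphi|^2+\varphi^2).
\end{equation}
The discrepancy $\xi$ is used in a related way in \cite{Calib}, to bound the mean curvature of level sets in $L^1$.

\subsection{Doubling}

Local arguments take place in the double of $M$, which is $M$ itself if $\partial M=\emptyset$. In Fermi coordinates the doubled metric is Lipschitz, and the even extension of $u$ is a $C^2$ weak solution. By adding the contributions of the two halves, stability in a ball passes to the double, as does \eqref{eq:stab}, and \eqref{eq:stress} holds there without boundary term.

Fix a finite atlas of the double. A \emph{chart centered at $x$} is one of its charts, followed by an affine map that sends $x$ to $0$ and makes $g_{ab}(0)=\delta_{ab}$. We fix $r_0>0$ so small that these charts cover $B_{r_0}(x)$ and that, when a ball of radius at most $r_0$ is rescaled to unit size, the metric is close to the Euclidean one in the Lipschitz norm. The constants in \eqref{eq:decay}, \eqref{eq:gradxi} and \eqref{eq:stab} are unaffected by the rescaling $(g,\eps)\mapsto(r^{-2}g,\eps/r)$ for $r\le1$.

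\subsection{Classification of stable objects}\label{sec:Inputs}

\begin{theorem}[\cite{CFFFS,LLW1} for $n=3$; \cite{OAI} for $n\le7$]\label{thm:DG}
For $n\le7$, every stable solution $u:\R^n\to[-1,1]$ of $\Delta u=u^3-u$ equals $\pm1$ or $H(a\cdot x+b)$, with $|a|=1$ and $b\in\R$.
\end{theorem}

\begin{theorem}[\cite{dCP,FCS,Pog,CL,CLMS,Maz,HLW}]\label{thm:SB}
For $3\le n\le7$, every complete, connected, two-sided, stable minimal hypersurface immersed in $\R^n$ is a hyperplane.
\end{theorem}

Neither statement assumes any growth of energy or volume.

\section{Microscopic behavior}\label{sec:Micro}

In this section we show that the zero set of a stable solution consists of graphs of definite size. At the scale $\eps$ this follows from Theorem~\ref{thm:DG}.

\begin{lemma}\label{lem:1D}
For every $\delta>0$ there is $\Lambda$ with the following property. If $\Lambda\eps\le1$, $u$ is stable in $B_{\Lambda\eps}(x)$ and $|u(x)|\le1-\delta$, then in any chart centered at $x$ the function $y\mapsto u(\eps y)$ is $\delta$-close in $C^1(B_{1/\delta})$ to some $H(a\cdot y+b)$, with $|a|=1$ and $H(b)=u(x)$.
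\end{lemma}

\begin{proof}
A sequence of counterexamples with $\Lambda\to\infty$ would subconverge in $C^1_{\rm loc}$ to a stable entire solution not listed in Theorem~\ref{thm:DG}.
\end{proof}

\subsection{Flat cylinders}

\begin{definition}
We say that $u$ is \emph{flat} in $B_r(x)$ if, in some chart centered at $x$,
\begin{equation}\label{eq:flat}
|(\partial_1u,\dots,\partial_{n-1}u)|<\tfrac1{100}|\partial_nu|
\end{equation}
at all points of $B_r(x)$ where $|u|\le1/2$.
\end{definition}

Put $m=n-1$. For $p=(y,t)\in\R^m\times\R$ let $D_s(y)$ be the ball in $\R^m$ and $\Cyl_s(p)=D_s(y)\times(t-s,t+s)$. We omit the center when it is the origin. We denote by $(\mathfrak F)$ the following setting:
\begin{quote}
$u_j$ is a sequence of solutions written in rescaled charts, with rescaled metrics $g_j$ and rescaled parameters $\eps_j\to0$. Each $u_j$ is stable in $\Cyl_4$ and satisfies \eqref{eq:flat} on $\Cyl_4\cap\{|u_j|\le1/2\}$.
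\end{quote}
We always take $j$ large and often omit it. A \emph{sheet} is a component of $\Gamma\cap\Cyl_4$ that meets $\Cyl_3$. It is the graph of a function $f$ on $D_4$ with $|Df|<1/100$. The sheets are ordered by height and cut the cylinder into \emph{gaps}. We record three consequences of Lemma~\ref{lem:1D}.
\begin{enumerate}[label={\normalfont(F\arabic*)}]
\item\label{F1} The vertical distance between distinct sheets over $D_3$, divided by $\eps$, tends to infinity uniformly.
\item\label{F2} Fix $\delta>0$. For $|t|\le1-\delta$, each sheet $f$ lies within $O(\eps)$ of a graph $f^t$ over $D_3$ contained in $\{u=t\}$. Uniformly, $Df^t-Df=o(1)$, and $\eps|\nabla u|=w/\sqrt2+o(1)$ along $f^t$. In compact subsets of $\Cyl_3$ these graphs exhaust $\{u=t\}$. We call the union of the $f^t$ with $|t|\le1/2$ the \emph{layer} of $f$. It carries energy at least $c>0$.
\item\label{F3} In $\Cyl_{5/2}$ we have $w\le Ce^{-c\min\{h,1\}/\eps}$, where $h$ is the vertical distance to the nearest sheet; this uses \eqref{eq:decay}. Hence $\int w^2\,dx_n\le C\eps$ along any vertical segment of $\Cyl_{5/2}$ contained in a gap, and each gap carries energy at most $C$ in $\Cyl_{5/2}$.
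\end{enumerate}

\begin{proposition}\label{prop:C1}
In the setting $(\mathfrak F)$, suppose that $g_j$ converges in the Lipschitz norm to a smooth metric $g_\infty$. Then every sequence of sheets $f_j$ of $u_j$ meeting $\Cyl_1$ has a subsequence converging in $C^1(D_2)$ to a $g_\infty$-minimal graph.
\end{proposition}

\begin{proof}
Let $f=f_j$, let $Z$ be its layer, and fix $y_0\in D_2$. In this proof discs are centered at $y_0$ and cylinders at $(y_0,f(y_0))$. We consider radii $\Lambda_0\eps\le s\le1/10$, with $\Lambda_0$ a large constant. Since $\rho\le C/\eps$ and $w\le1$, a standard cutoff in \eqref{eq:stab} gives
\begin{equation}\label{eq:crude}
\int_{\Cyl_{3s}}\rho|\nabla\nu|^2\le C\eps^{-1}s^{m-1},\qquad \int_{\Cyl_{3s}}|\xi|w\le C\eps s^{m-1}.
\end{equation}
The main point is to improve the second bound by a power of $\eps/s$ on a single layer.

\smallskip\textbf{Step 1.} Number the sheets $f_{(i)}$ in increasing order, with $f_{(0)}=f$. Let $d_i=f_{(i+1)}-f_{(i)}$, and let $\Sigma_i$ be the strip $\{|x_n-\frac12(f_{(i)}+f_{(i+1)})|<\eps\}$. We claim that, for some constant $\gamma\in(0,1/4]$,
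\begin{equation}\label{eq:strip}
\int_{\Sigma_i\cap\Cyl_{2s}}w^2\le C\eps s^m(\eps/s)^{2\gamma}.
\end{equation}
By \ref{F3}, $w^2\le Ce^{-c_0d_i/\eps}$ on this set. So we may assume that $\Sigma_i$ meets $\Cyl_{2s}$ and that $d_i<s$ somewhere in $D_{2s}$. Then the part of the gap above $D_{2s}$ lies in $\Cyl_{3s}$. For $y\in D_{2s}$ let $I_y$ be the vertical segment crossing the gap, and put
\[
\alpha(y)=\int_{I_y}\rho|\nabla\nu|\,dx_n,\qquad \beta(y)=\eps^{-1}\int_{I_y}|\xi|w\,dx_n .
\]
We have $w=1$ at the endpoints of $I_y$ and $|\nabla\log w|\le C/\eps$. Thus $w\ge w_0:=e^{-C_0d_i(y)/\eps}$ on $I_y$, and $w\ge c$ on an initial piece of length $\eps$. The latter fact and \eqref{eq:gradxi} give $\sup_{I_y}|\xi|\le C(\alpha+\beta)$.

If $\sup_{I_y}|\xi|<w_0^2/(8\eps)$, then $\rho\ge w_0^2/(4\eps)$ on $I_y$. Since $\nu$ points in nearly opposite directions at the two endpoints, $\alpha\ge cw_0^2/\eps$. In all cases, therefore, $w_0^2\le C\eps(\alpha+\beta)$. By \ref{F3}, the integral of $\rho$ over this part of the gap is at most $Cs^m$. Cauchy--Schwarz and \eqref{eq:crude} now yield
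\[
\fint_{D_{2s}}e^{-2C_0d_i/\eps}\,dy\le C(\eps/s)^{1/2}.
\]
We may assume $c_0\le2C_0$. Jensen's inequality then gives \eqref{eq:strip} with $\gamma=c_0/(8C_0)$.

\smallskip\textbf{Step 2.} Let $\ell$ be the function that is locally constant outside the strips, equals $i$ on the sheet $f_{(i)}$, and is affine in $x_n$ across each strip. For an integer $k\ge1$ apply the second inequality of \eqref{eq:stab} to $\varphi=\zeta\,(1-|\ell|/k)_+$, where $\zeta$ is a cutoff between $\Cyl_s$ and $\Cyl_{2s}$. The support of $\varphi$ meets at most $2k$ gaps. By \ref{F3} and \eqref{eq:strip},
\[
\int_{Z\cap\Cyl_s}|\xi|\le Cs^m\bigl(k\,(\eps/s)^2+k^{-1}(\eps/s)^{2\gamma}\bigr).
\]
Choosing $k=\lceil(s/\eps)^{1-\gamma}\rceil$ we obtain
\begin{equation}\label{eq:improved}
\int_{Z\cap\Cyl_s}|\xi|\le Cs^m(\eps/s)^{1+\gamma}.
\end{equation}

\smallskip\textbf{Step 3.} Fix a non-negative $\chi\in C^1_c(-\frac12,\frac12)$ such that $d\pi(t)=\chi(t)(1-t^2)\,dt/\sqrt2$ is a probability measure. Let $\psi$ be Lipschitz with compact support in $D_s$. Apply \eqref{eq:stress} to a field equal to $\psi(y)\partial_n$ on $Z$ and to zero on the other layers. Note that $|\rho-|\nabla u|w/\sqrt2|\le2|\xi|$. If $\mathcal A(x,p)$ is the area integrand of $g_j$ for graphs, the coarea formula gives
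\begin{equation}\label{eq:weak}
\left|\int d\pi(t)\int_{D_s}\bigl(\mathcal A_p\cdot D\psi+\mathcal A_{x_n}\psi\bigr)\bigl((y,f^t),Df^t\bigr)\,dy\right|\le C\int_Z|\xi|\bigl(\eps^{-1}|\psi|+|D\psi|\bigr).
\end{equation}
Let $\mathbf a(p)=\mathcal A_p((y_0,f(y_0)),p)$ and let $Z_y$ be the vertical fiber of $Z$. Since $|Df^t-Df|\le C\eps+C\int_{Z_y}|\nabla\nu|$, we deduce from \eqref{eq:improved} and \eqref{eq:weak} that
\begin{equation}\label{eq:frozen}
\left|\fint_{D_s}\mathbf a(Df)\cdot D\psi\right|\le \fint_{D_s}G|D\psi|+C\,\frac{\omega(s)}s\sup|\psi|,
\end{equation}
where $\omega(s)=s+(\eps/s)^\gamma$ and $G(y)=Cs+C\int_{Z_y}(|\nabla\nu|+|\xi|)$. The fiber $Z_y$ has length at most $C\eps$, and on it $\rho\ge c/\eps$ and $|\xi|\le C/\eps$. Hence
\[
G^2\le Cs^2+C\eps^2\int_{Z_y}\rho|\nabla\nu|^2+C\int_{Z_y}|\xi| ,
\]
and $\fint_{D_s}G^2\le C\omega(s)$ by \eqref{eq:crude}.

\smallskip\textbf{Step 4.} Modify $\mathbf a$ for $|p|\ge1/2$ so that it is the gradient of a smooth, uniformly convex function with bounded Hessian. Let $v$ solve $\dv\mathbf a(Dv)=0$ in $D_s$ with $v=f$ on $\partial D_s$. Then $|f-v|\le Cs$. By approximation we may take $\psi=f-v$ in \eqref{eq:frozen}, which gives $\fint_{D_s}|Df-Dv|^2\le C\omega(s)$.

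Let $(Df)_s$ be the mean of $Df$ on $D_s$, and set $\Phi(s)^2=\fint_{D_s}|Df-(Df)_s|^2$. The De Giorgi--Nash estimate for the derivatives of $v$ provides a constant $\theta\in(0,1)$ with
\[
\Phi(\theta s)\le\tfrac12\Phi(s)+C\omega(s)^{1/2}.
\]
Iterating from $s=1/10$ we find $\kappa>0$ such that $\Phi(s)\le C(s^\kappa+(\eps/s)^\kappa)$. Summing over dyadic radii,
\[
|(Df)_{\Lambda\eps}-(Df)_s|\le C(s^\kappa+\Lambda^{-\kappa})\qquad\text{if }\Lambda_0\le\Lambda\le s/\eps .
\]
For fixed $\Lambda$, Lemma~\ref{lem:1D} gives $Df(y_0)-(Df)_{\Lambda\eps}\to0$ uniformly in $y_0$. Consequently
\[
\limsup_{j\to\infty}\,\sup_{y_0}|Df_j(y_0)-(Df_j)_s|\le Cs^\kappa .
\]
Pass to a subsequence along which $f_j$ converges uniformly. For fixed $s$ the means $(Df_j)_s$ converge uniformly in $y_0$, so the convergence is in $C^1$. Finally, for fixed $s$ and $\psi$ the right-hand side of \eqref{eq:weak} is $O(\eps^\gamma)$. By \ref{F2}, the limit is a weak solution of the minimal surface equation of $g_\infty$, and thus a smooth one.
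\end{proof}

\subsection{Limit laminations}\label{sec:Lam}

We apply Proposition~\ref{prop:C1} in two cases: to blow-ups converging to Euclidean space, and to a fixed open subset of a closed manifold. Suppose that $(\mathfrak F)$ holds around every point. Along a subsequence, the zero sets $\Gamma_j$ converge locally in the Hausdorff sense to a closed set $\lam$. Locally, $\lam$ is a union of ordered minimal graphs of bounded slope, and these are disjoint or equal by the maximum principle. So $\lam$ is a minimal lamination. Its curvature is bounded in terms of the size of the flat cylinders.

We recall a standard dichotomy. By the Harnack inequality, a leaf $L$ of a minimal lamination is either accumulated by other local graphs at all of its points, or at none. In the first case $L$ is a \emph{limit leaf}, and the normalized distances to the nearby graphs subconverge to a positive Jacobi field on its universal cover. In the second case $L$ is \emph{isolated}. Then the number $N_j\ge1$ of sheets of $\Gamma_j$ near a point of $L$ is constant along any compact connected subset of $L$, for $j$ large. We write $J_j$ for the form \eqref{eq:SZ} of $u_j$.

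\begin{lemma}\label{lem:isolated}
Let $L$ be an isolated leaf of $\lam$ and $\varphi\in C^\infty_c(L)$. Then $\varphi$ has an extension $\bar\varphi$, supported in any prescribed neighborhood of $\supp\varphi$, such that
\[
\limsup_{j\to\infty}\frac{J_j(\bar\varphi)}{N_j}\le\sigma\,Q_L(\varphi),\qquad Q_L(\varphi):=\int_L|\nabla\varphi|^2-\bigl(|A|^2+\Ric(\nu_L,\nu_L)\bigr)\varphi^2 .
\]
\end{lemma}

\begin{proof}
Extend $\varphi$ constantly along short normal segments and cut it off before reaching the rest of $\lam$. By \ref{F2}, \ref{F3} and Proposition~\ref{prop:C1}, near $\supp\varphi$ the measures $N_j^{-1}\rho\,d\mathrm{vol}$ converge to $\sigma$ times the area measure of $L$. They also concentrate where $\nu$ is close to $\pm\nu_L$. This handles the gradient and Ricci terms, and the boundary term is non-positive.

Finally, $|\nabla\nu|$ dominates the norm of the second fundamental form $A_t$ of $\{u=t\}$. Thus
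\[
\int\rho|\nabla\nu|^2\bar\varphi^2\ge\int_{-1+\delta}^{1-\delta}\Bigl(\frac{1-t^2}{\sqrt2}-o(1)\Bigr)\int_{\{u=t\}}|A_t|^2\bar\varphi^2\,dt .
\]
Each of these level sets consists locally of $N_j$ graphs converging to $L$ in $C^1$, uniformly. The weighted integral of $|A|^2$ is lower semicontinuous under this convergence. We conclude by letting $j\to\infty$ and then $\delta\to0$.
\end{proof}

Here $Q_L$ acts on functions, even if $L$ is one-sided. If $Q_L\ge0$, then $L$ carries a positive supersolution of the Jacobi equation \cite{FCS}, so its universal cover is stable.

\subsection{Sheeting}

\begin{theorem}\label{thm:sheeting}
There is $c=c(M,g)>0$ such that, if $u$ is stable in $B_R(x)$ with $R\le1$ and $\eps\le cR$, then $u$ is flat in $B_{cR}(x)$.
\end{theorem}

\begin{proof}
Take counterexamples $u_j$, $x_j$, $R_j$ with $c_j\to0$. Let $r(y)$ be the supremum of the radii $r\le r_0$ such that $u_j$ is flat in $B_r(y)$. By Lemma~\ref{lem:1D}, $r(y)/\eps_j\to\infty$ uniformly on $B_{R_j/2}(x_j)$. Choose $y_j$ in this ball where $(R_j/2-\dist(x_j,y))/r(y)$ is at least half of its supremum. Call this value $\Lambda_j$ and set $r_j=r(y_j)$. Then $\Lambda_j\to\infty$, $r_j\to0$, and $r\ge r_j/4$ on $B_{\Lambda_jr_j/2}(y_j)$.

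Rescale by $1/r_j$ around $y_j$. The metrics converge to the Euclidean one, locally in the Lipschitz norm, and $(\mathfrak F)$ holds at a fixed scale around every point of $\R^n$. We obtain a minimal lamination $\lam$ of $\R^n$, possibly empty, whose leaves are complete. Every leaf has stable universal cover: for isolated leaves this follows from Lemma~\ref{lem:isolated} and the stability of $u_j$. By Theorem~\ref{thm:SB}, $\lam$ consists of parallel hyperplanes. Proposition~\ref{prop:C1} and \ref{F2} now show that $u_j$ is flat in $B_{2r_j}(y_j)$ for $j$ large. This contradicts the definition of $r_j$.
\end{proof}

\section{Macroscopic behavior}\label{sec:Macro}

In this section and the next two, $u_j$ is a sequence of solutions with
\[
\ind(u_j)\le I,\qquad E_j:=E_{\eps_j}(u_j)\to\infty .
\]
In particular $\eps_j\to0$. We write $E_j(U)$ for the energy in $U$ and pass to subsequences freely.

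\subsection{Points of index concentration}

Let $s_j(x)$ be the supremum of the radii $r\le1$ such that $u_j$ is stable in $B_r(x)$. These functions are $1$-Lipschitz, so we may assume that they converge uniformly to a function $s_\infty$. There cannot be $I+1$ disjoint balls $B_{r_i}(x_i)$ with $s_\infty(x_i)<r_i\le1$. Hence $\sing=\{s_\infty=0\}$ has at most $I$ points. Moreover
\begin{equation}\label{eq:radius}
s_\infty\ge c\,\dist(\cdot,\sing)\quad\text{near }\sing,
\end{equation}
since otherwise infinitely many such disjoint balls would accumulate at $\sing$. By Theorem~\ref{thm:sheeting}, $(\mathfrak F)$ holds around every $x\notin\sing$, at a scale comparable to $s_\infty(x)$.

\begin{lemma}\label{lem:mono}
There is a compact set $K\subset M\setminus\sing$ with $E_j(K)\ge cE_j$. If $\Ric\ge0$, then also $E_j(B_r(p))\le Cr^{n-1}E_j$ for all $p\in M$ and $r>0$.
\end{lemma}

\begin{proof}
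Let $\zeta$ be non-increasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. In a chart of the double centered at $p$, apply \eqref{eq:stress} with $\chi=1$ and $X=\zeta(|x|/r)\,x^a\partial_a$. We have $|T|\le Ce$ and $\tr T=(n-1)e+\xi\ge(n-2)e$. So, for small $r$, the energy in $\{|x|<r/2\}$ is at most a constant times the energy in $\{r/2\le|x|\le r\}$. This gives the first claim.

If $\Ric\ge0$, then $\xi\ge0$ by Lemma~\ref{lem:Modica}. Since $T\le e\,g$, the function $\Theta(r)=\int\zeta(|x|/r)\,e$ satisfies $(n-1-Cr)\Theta\le(1+Cr)\,r\,\Theta'$. Integration gives the second claim.
\end{proof}

\subsection{Counting the sheets}

For the rest of this section we fix a compact set $K$, a relatively open set $U$, and integers $N_j$ such that
\begin{equation}\label{eq:KU}
K\subset U\subset M\setminus\sing,\qquad N_j\to\infty,\qquad E_j(U)\le CN_j .
\end{equation}
Constants may depend on these data, but not on $j$.

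\begin{lemma}\label{lem:phase}
There are admissible functions $\phi_j$ with values in $[-1,1]$ such that:
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item $\int_K\rho|\nabla\phi_j|^2=o(N_j)$;
\item $\limsup_{j}N_j^{-1}\int_{K\cap\{\phi_j\in\mathcal I\}}\rho\le C|\mathcal I|^{1/2}$ for every interval $\mathcal I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r>0$ so small that, for $x\in K$ and $j$ large, $B_{20r}(x)\subset U$ and $u_j$ is stable and flat in $B_{20r}(x)$. Cover $K$ by finitely many balls $B_a=B_r(x_a)$, independent of $j$. Rescaling the chart at $x_a$ by $1/(2r)$, we are in the setting $(\mathfrak F)$ with $B_{3r}(x_a)\subset\Cyl_2$.

For $x\in B_{3r}(x_a)\setminus\Gamma_j$ let $k_a(x)$ be the number of sheets below $x$. By \ref{F2} and \eqref{eq:KU}, $0\le k_a\le CN_j$. Fix a smooth odd function $h:[-1,1]\to[-1,1]$ equal to $1$ on $[1/2,1]$, and set
\[
\lambda_a=k_a-\frac12\,h\Bigl(\operatorname{sign}(u)\,\frac{\partial_nu}{|Du|}\Bigr).
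\]
This equals $k-\frac12$ on both sides of the $k$-th sheet within its layer. So $\lambda_a$ extends to a locally Lipschitz function on $\{\nabla u\ne0\}$, with $|\lambda_a-k_a|\le\frac12$ and $|\nabla\lambda_a|\le C(1+|\nabla\nu|)$. By \eqref{eq:stab},
\begin{equation}\label{eq:lambda}
\int_{B_a}\rho|\nabla\lambda_a|^2\le CN_j .
\end{equation}

Suppose that $B_a$ meets $B_b$. On the connected set $B_b$, the functions $k_a$ and $k_b$ are locally constant off $\Gamma_j$. Each increases by one across $\Gamma_j$ in the vertical direction of its own chart. The two vertical fields are nearly constant on $B_b$, and both are nearly normal to $\Gamma_j$. Hence they induce the same coorientation on all of $\Gamma_j\cap B_b$, or opposite coorientations on all of it. It follows that
\begin{equation}\label{eq:periods}
k_a=\pm k_b+p_{ab}\quad\text{on }B_b\setminus\Gamma_j,\qquad p_{ab}\in\Z .
\end{equation}
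The integers $p_{ab}$ depend on $j$, but their number $P$ does not. By Dirichlet's theorem there is an integer $1\le q_j\le N_j^{1/2}$ such that every $q_jp_{ab}/N_j$ is within $2N_j^{-1/(2P)}$ of an integer. Thus $\vartheta_j=2\pi q_j/N_j$ tends to zero, and $\vartheta_jp_{ab}\to0$ modulo $2\pi$.

Take fixed smooth functions $\zeta_a\ge0$ supported in $B_a$, whose sum is at most $1$ and equals $1$ near $K$. Define
\[
\phi_j=\sum_a\zeta_a\cos(\vartheta_j\lambda_a).
\]
By \eqref{eq:periods}, the functions $\cos(\vartheta_j\lambda_a)$ and $\cos(\vartheta_jk_b)$ differ by $o(1)$, uniformly on $B_a\cap B_b$. Since $\sum_a\nabla\zeta_a=0$ on $K$, there we have $|\nabla\phi_j|\le o(1)+\vartheta_j\sum_a\zeta_a|\nabla\lambda_a|$. Together with \eqref{eq:lambda}, this proves (1).

For (2), note that $\phi_j=\cos(\vartheta_jk_b)+o(1)$ on $K\cap B_b$, and that each gap carries bounded energy in $B_b$ by \ref{F3}. So it suffices to count the integers $0\le k\le CN_j$ for which $\vartheta_jk$ lies in one of two given arcs of $\R/2\pi\Z$ of length $C|\mathcal I|^{1/2}+o(1)$. These points make at most $Cq_j$ turns around the circle, in steps of size $\vartheta_j$. The count is therefore at most $(C|\mathcal I|^{1/2}+o(1))N_j+Cq_j$.
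\end{proof}

\begin{proposition}\label{prop:asymp}
Under \eqref{eq:KU}, every Lipschitz function $\varphi$ supported in $K$ satisfies
\[
\liminf_{j\to\infty}N_j^{-1}J_j(\varphi)\ge0 .
\]
\end{proposition}

\begin{proof}
Choose smooth functions $\tilde\zeta_a$ supported in the balls $B_a$, with $\sum_a\tilde\zeta_a^2=1$ near $K$. Since $u_j$ is stable in each ball, every admissible $\psi$ supported in $K$ satisfies
\begin{equation}\label{eq:lower}
J_j(\psi)=\sum_aJ_j(\tilde\zeta_a\psi)-\int\rho\,\psi^2\sum_a|\nabla\tilde\zeta_a|^2\ge-C\int\rho\,\psi^2 .
\end{equation}
Given $\delta>0$, choose smooth functions $F_1,\dots,F_L$ on $[-1,1]$ with $\sum_lF_l^2=1$. We ask that each be supported in an interval of length $\delta$, and that $F_l$ and $F_{l'}$ have disjoint supports when $|l-l'|\ge2$. Put $\psi_l=\varphi F_l(\phi_j)$. By Lemma~\ref{lem:phase}(1),
\[
\sum_lJ_j(\psi_l)=J_j(\varphi)+\int\rho\,\varphi^2|\nabla\phi_j|^2\sum_lF_l'(\phi_j)^2=J_j(\varphi)+o(N_j).
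\]
The functions $|\nabla u_j|\psi_l$ with $l$ of a given parity are pairwise $Q$-orthogonal. By \eqref{eq:SZ}, at most $2I$ terms on the left are negative. By \eqref{eq:lower} and Lemma~\ref{lem:phase}(2), each term is at least $-(C\delta^{1/2}+o(1))N_j$, with $C$ independent of $\delta$. Hence the lower limit in the statement is at least $-2IC\delta^{1/2}$, and $\delta$ is arbitrary.
\end{proof}

\section{Ambient manifolds of non-negative Ricci curvature}\label{sec:Ric}

\begin{proof}[Proof of Theorem~\ref{thm:Ric}]
If the statement fails, there is a sequence as in Section~\ref{sec:Macro}. For small $r$ let $\varphi$ be the logarithmic cutoff that vanishes on $B_{r^2}(\sing)$ and equals $1$ outside $B_r(\sing)$. Since $n\ge3$, Lemma~\ref{lem:mono} gives $\int\rho|\nabla\varphi|^2\le CE_j/|\log r|$. Apply Proposition~\ref{prop:asymp} with $U=M\setminus\sing$ and $N_j=\lceil E_j\rceil$, and let $r\to0$. As $\Ric$ and $\II$ are non-negative, we obtain
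\begin{equation}\label{eq:vanish}
\int_K\rho\Ric(\nu,\nu)+\int_{K\cap\partial M}\rho\,\II(\nu,\nu)=o(E_j)\quad\text{for every compact }K\subset M\setminus\sing .
\end{equation}

Let $\chi$ be as in the proof of Proposition~\ref{prop:C1}. By Lemma~\ref{lem:mono} and \ref{F3}, some flat cylinder of fixed size, away from $\sing$, contains at least $cE_j$ sheets. By \ref{F2}, it follows that
\begin{equation}\label{eq:mass}
\int_K\chi(u_j)\rho\ge cE_j\quad\text{for some compact }K\subset M\setminus\sing .
\end{equation}
In case (i) this contradicts \eqref{eq:vanish}.

Consider case (ii). Since $\xi\ge0$, the tensor $T$ is at every point a non-negative combination of orthogonal projections onto hyperplanes. So $E_j^{-1}\chi(u_j)T$ defines an $(n-1)$-varifold of bounded mass on $M$. Let $V$ be a limit of these varifolds. It is non-zero by \eqref{eq:mass}, and $\|V\|(B_r(p))\le Cr^{n-1}$ by Lemma~\ref{lem:mono}.

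Let $X$ be a $C^1$ field vanishing near $\sing$, not necessarily tangent to $\partial M$. By \eqref{eq:stab} and a finite covering, the first term on the right of \eqref{eq:stress} is bounded by
\[
C\eps_j^{-1}\int_{\supp X}|\xi|w\le C\int_Mw^2\le C\eps_jE_j .
\]
The boundary term is $o(E_j)$ by \eqref{eq:vanish}, because $\II>0$ and $\chi(u_j)e\le C\rho$ on $\supp X$ by \ref{F2}. Therefore $\int\dv_\Pi X\,dV(x,\Pi)=0$. By the mass bound and a cutoff, this holds for all $C^1$ fields on $M$.

We exclude such a varifold by the maximum principle, as in \cite{Whi10}. Let $x_0$ be a point of $\supp\|V\|$ closest to $\partial M$, at distance $d_0$. There is a smooth function $h$ near $x_0$ with
\[
h\ge\dist(\cdot,\partial M),\qquad h(x_0)=d_0,\qquad|\nabla h(x_0)|=1,\qquad \tr_{\nabla h^\perp}\nabla^2h(x_0)<0 .
\]
If $d_0=0$, take the distance itself. Otherwise, take the lengths of the curves obtained by varying a shortest geodesic from $\partial M$ to $x_0$, using parallel fields in the normal directions. The second variation formula gives the last inequality, since $\Ric\ge0$ and $\II>0$.

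After adding $\dist(\cdot,x_0)^4$ to $h$, the sets $\supp\|V\|\cap\{h<d_0+\delta\}$ shrink to $x_0$ as $\delta\to0$. Let $\tau=(d_0+\delta-h)_+$ and $X=-\tau^2\nabla h$, cut off outside a fixed neighborhood of $x_0$. Near $x_0$, for every hyperplane $\Pi$,
\[
\dv_\Pi X\ge\tau^2\bigl(2\delta^{-1}|\nabla_\Pi h|^2-\tr_\Pi\nabla^2h\bigr).
\]
For small $\delta$ the bracket is positive for all $\Pi$. Hence $\int\dv_\Pi X\,dV>0$, a contradiction.
\end{proof}

\section{Three-manifolds of positive scalar curvature}\label{sec:Scal}

We use two further results on minimal surfaces in three-manifolds.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item\label{MPR} A minimal lamination of a punctured ball $B_r(p)\setminus\{p\}$ with $|A|\le C/\dist(\cdot,p)$ extends to a minimal lamination of $B_r(p)$ \cite[Theorem 1.1]{MPR}.
\item\label{SY} In a closed three-manifold of positive scalar curvature, every complete, connected, two-sided, stable immersed minimal surface is compact \cite{SY,GL}.
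\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:Scal}]
Suppose again that there is a sequence as in Section~\ref{sec:Macro}.

\smallskip\textbf{Step 1.} By Section~\ref{sec:Lam}, the zero sets converge to a minimal lamination $\lam$ of $M\setminus\sing$. By \eqref{eq:radius} its curvature is at most $C/\dist(\cdot,\sing)$ near $\sing$, so by \ref{MPR} it extends to a lamination $\bar\lam$ of $M$. The universal cover of a limit leaf of $\bar\lam$ would carry a positive Jacobi field. It would then be compact by \ref{SY}, contradicting bumpiness. So all leaves are isolated, and $\bar\lam$ is a closed embedded minimal surface.

By Lemma~\ref{lem:mono} and \ref{F3}, there is a component $L$ of $\bar\lam$ such that the number $N_j$ of sheets along the connected surface $L\setminus\sing$ tends to infinity. Given $\varphi\in C_c^\infty(L\setminus\sing)$, a small neighborhood $U$ of its support satisfies $E_j(U)\le CN_j$. Lemma~\ref{lem:isolated} and Proposition~\ref{prop:asymp} give $Q_L(\varphi)\ge0$. Points have zero capacity in $L$, so the lowest eigenvalue $\mu$ of $Q_L$ is non-negative. Bumpiness, applied to $L$ or to its two-sided cover, gives $\mu>0$.

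\smallskip\textbf{Step 2.} We show that $N_j=1$ for $j$ large, which is a contradiction. After passing to a double cover of a tubular neighborhood, we may assume that $L$ is two-sided. Let $z$ be the signed distance from $L$. Choose $\Omega=\{|z|<z_0\}$ so thin that $\bar\Omega\cap(\bar\lam\cup\sing)=L$. By Lemma~\ref{lem:1D} and \eqref{eq:decay}, on each compact subset of $\bar\Omega\setminus L$ we have $1-|u|\le e^{-c/\eps}$ for $j$ large. Changing sign if necessary, assume that $u>0$ on $\{z=z_0\}$.

Let $\varphi_1>0$ be the first eigenfunction of $Q_L$. For $0<t\le t_0$ let $d_t$ be the signed distance from $\{z=t\varphi_1\}$. On that surface $\Delta d_t=t\mu\varphi_1+O(t^2)$. So, if $z_0$ and then $t_0$ are small, there is $a>0$ with $\Delta d_t\ge6at-C|d_t|$ on $\bar\Omega$. Define
\[
v_t=H(d_t/\eps)-a\eps t .
\]
Since $3H^2-1=2-3\sqrt2H'$ and $|d_t|H'(d_t/\eps)\le C\eps$,
\[
\eps^2\Delta v_t-(v_t^3-v_t)\ge a\eps t\,(6H'+3H^2-1)-C\eps^2\ge2a\eps t-C\eps^2 .
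\]
Thus $v_t$ is a strict subsolution for $C_1\eps\le t\le t_0$, with $C_1$ a large constant.

For these $t$ we have $v_t<u$ on $\partial\Omega$: indeed $v_t<-1$ on $\{z=-z_0\}$, and $v_t<1-aC_1\eps^2<u$ on $\{z=z_0\}$. Also $v_{t_0}<u$ on all of $\bar\Omega$, because $v_{t_0}<-1$ where $z\le\frac12t_0\min\varphi_1$, and $u$ is exponentially close to $1$ elsewhere. A strict subsolution cannot touch $u$ from below at an interior point. Decreasing $t$, we obtain $v_{C_1\eps}<u$ in $\Omega$, so $u>0$ where $z\ge C\eps$.

The same argument on the other side gives $\Gamma_j\cap\Omega\subset\{|z|\le C\eps_j\}$. By \ref{F1}, only one sheet fits in this region near a point of $L\setminus\sing$.
\end{proof}

\section{Families with bounded index and unbounded energy}\label{sec:Examples}

The first example shows that a closed manifold with $\Ric\ge0$ need not satisfy the conclusion of Theorem~\ref{thm:Ric}.

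\begin{example}
On $\R^n/\Z^n$ fix $k\in\N$ and put $\theta=x_1+kx_2$. For small $\eps$ there is a $1$-periodic solution $\Psi$ of $\eps^2(1+k^2)\Psi''=\Psi^3-\Psi$ with two zeros per period. Then $u=\Psi(\theta)$ solves \eqref{eq:AC}, and its energy tends to $2\sigma\sqrt{1+k^2}$ as $\eps\to0$.

The form $Q$ splits orthogonally between functions of $\theta$ and functions with zero mean on the fibers of $\theta$. On the first space the index is at most two, by Sturm's theorem, since $\Psi'$ is in the kernel and has two zeros. On the second space, the derivatives along the fibers contribute at least $c_k\eps\int\varphi^2$. Here $\xi$ is the constant $(\min w)^2/(4\eps)$. So, by the one-dimensional form of \eqref{eq:wtest}, the rest of $Q$ is at least $-\eps^{-1}(\min w)\int\varphi^2$. As $\min w$ is exponentially small, $\ind(u)\le2$ for $\eps$ small depending on $k$.
\end{example}

The second shows that Theorem~\ref{thm:Scal} fails without bumpiness, even for $I=0$.

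\begin{example}\label{ex:warped}
On $S^1\times S^2$ take the metric $dt^2+h(t)^2g_{S^2}$, where $h$ is smooth, $C^2$-close to $1$, and has infinitely many strict local minima. The scalar curvature is positive. A function of $t$ with values $\pm1$ that jumps at $2k$ of these minima is an isolated local minimizer of the perimeter among such functions. By Kohn--Sternberg \cite{KS}, it is the limit as $\eps\to0$ of local minimizers of $E_\eps$ among functions of $t$, whose energies are at least $ck$. These solve \eqref{eq:AC}. They are stable, because the lowest eigenfunction of $Q$ is rotationally invariant.
\end{example}

\end{document}
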